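\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}

\title{Sharp mixing times for Ising--Gibbs samplers\\ up to and at the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the worst-case mixing time of the Gibbs sampler for the Ising model on graphs of maximum degree $d\ge3$, in the whole uniqueness region and on its boundary. Suppose that all interactions are at most $\beta$ in absolute value and that
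\[
\delta=1-(d-1)\tanh\beta\ge0 .
\]
We show that on every graph with $n$ vertices, with any signs of the interactions and any external fields, the discrete time mixing time is at most
\[
Cn\,\frac{\log(2+\delta^2n)}{\delta+n^{-1/2}},
\]
and the continuous time spectral gap is at least $(\delta+n^{-1/2})/C$, where $C$ is an absolute constant. For each fixed $d$, both bounds are attained up to constants for all $n$ and $\delta$.

In particular, the critical model mixes in $O(n^{3/2})$ steps. This matches the known lower bound, whereas the best previous upper bound was $O(n^{2+2/(d-2)}\log n)$. The main step is to show that a weak Gaussian field of variance $t$ lowers the susceptibility to at most $(1+o(1))/t$ on every graph.
\end{abstract}

\section{Introduction}

The Gibbs sampler, or Glauber dynamics, is the basic local Markov chain for a spin system. A central question is how much can be said about its speed from the maximum degree $d$ and the interaction strength $\beta$ alone. For the ferromagnetic Ising model, Mossel and Sly \cite{MS} found the exact threshold. If $(d-1)\tanh\beta<1$, then on every graph and for all external fields the mixing time is at most $C(d,\beta)\,n\log n$, and the continuous time spectral gap is bounded below. If $(d-1)\tanh\beta>1$, the mixing time on random regular graphs is exponential. The threshold is that of uniqueness on the $d$-regular tree. Spectral independence \cite{ALO} and related methods later extended the $O(n\log n)$ bound to antiferromagnets and to unbounded degrees, and gave entropy inequalities \cite{CLV,AJKPV,CE}.

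These results do not identify how the sampler slows down as the slack $\delta=1-(d-1)\tanh\beta$ tends to zero, and they do not apply at $\delta=0$. On the complete graph the answer is known \cite{LLP,DLP}. There the mixing time has order $n\delta^{-1}\log(\delta^2n)$ until $\delta$ reaches $n^{-1/2}$, and order $n^{3/2}$ in the critical window. The exponent $3/2$ is also an upper bound, up to a logarithm, for positive semidefinite interaction matrices of norm at most one \cite{CCYZ}. That condition does not reach the tree threshold on sparse graphs.

On general graphs, polynomial mixing at $\delta=0$ was proved by Bauerschmidt, Bodineau and Dagallier \cite[Example 6.19]{BBD} and by Prodromidis and Sly \cite{PS1}, both building on \cite{BD}. It was also proved by Chen, Chen, Yin and Zhang \cite{CCYZ}, who obtained the bound $O(n^{3+4/(d-2)}\log n)$ and gave examples that need $\Omega(n^{3/2})$ steps. Prodromidis and Sly \cite{PS2} proved the same lower bound for random regular graphs. Bencs et al.\ \cite{BGJ} lowered the upper exponent to $2+2/(d-2)$ on regular graphs. Pei \cite{Pei} obtained $O(n^{2+2/(d-2)}\log n)$ for zero-field ferromagnets on all graphs, and extended it slightly beyond the threshold. Below the threshold the same method gives a spectral gap of order $\delta^{2d/(d-2)}$. (The critical zero-field ferromagnet can be sampled in near-linear time by a different algorithm \cite{Miao}.)

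In this paper we close the gap between these upper and lower bounds. Our contributions are the following.
\begin{itemize}
\item We prove that the critical mixing time is $O(n^{3/2})$ on every graph, with no logarithmic factor.
\item We find the optimal joint dependence on $n$ and $\delta$ of the mixing time, the spectral gap and the constant in the tensorization of entropy. In each case no graph is slower than the complete graph by more than a constant factor.
\item The upper bounds hold for interactions of either sign and for all fields, with constants that do not depend on $d$.
\end{itemize}

Like the earlier work at criticality, we use stochastic localization. There are two obstacles to getting the right exponent from it.
\begin{itemize}
\item The usual argument bounds the covariance along the localization by its maximum over all external fields, and then exponentiates the integral of this bound. Constant factors in the covariance thus become exponents. The influence bounds of \cite{Pei} already have the optimal order, and the exponent $2+2/(d-2)$ is what they yield in this way.
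\item The fields created by the localization are random and reduce the covariance. But an entropy inequality must hold for every test function, and a test function may give all its weight to the rare fields for which there is no reduction.
\end{itemize}
We deal with the second obstacle by conditioning on the configuration that the localization is revealing. The test function is then a constant, while the noise is still Gaussian. We deal with the first by computing the effect of this noise on an arbitrary graph, including the exact leading constant.

We next state the results and fix notation. We then give a general theorem from which the upper bounds follow, and outline the proofs. The detailed proofs come next, and we end with lower bounds, infinite graphs and open problems.

\subsection{Our results}

All graphs are simple, and $n\ge2$ is the number of vertices. We write $\tmix$ for the discrete time mixing time and $\Gap$ for the continuous time spectral gap. These, and the sum $\cD_\mu$ of single-site entropies, are defined in Section~\ref{s:back}.

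\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that the following holds. Let $d\ge3$ and $\beta\ge0$ satisfy
\[
\delta:=1-(d-1)\tanh\beta\ge0 .
\]
Let $\mu$ be an Ising model on a graph with $n$ vertices and maximum degree at most $d$, with interactions in $[-\beta,\beta]$ and arbitrary external fields. Then
\[
\tmix\le Cn\,\frac{\log(2+\delta^2n)}{\delta+n^{-1/2}},
\qquad
\Gap\ge\frac{\delta+n^{-1/2}}{C},
\]
and for every $f>0$,
\begin{equation}\label{e:AT}
\Ent_\mu f\le\frac{C}{\delta+n^{-1/2}}\,\cD_\mu(f).
\end{equation}
If $\delta>0$, then $\Gap\ge\delta/C$ also on infinite graphs of maximum degree at most $d$.
\end{theorem}

At the threshold this reads $\tmix\le Cn^{3/2}$. With the lower bound of \cite{PS2}, it shows that the critical zero-field ferromagnet on a random $d$-regular graph has mixing time $\Theta(n^{3/2})$ with high probability. The same order persists through the critical window.

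\begin{theorem}\label{t:super}
In the setting of Theorem~\ref{t:main}, suppose instead that $(d-1)\tanh\beta=1+\eps$ with $0\le\eps\le1/10$. Then, for an absolute constant $C$,
\[
\tmix\le Cn^{3/2}e^{C\eps^2n},\qquad \Gap\ge C^{-1}n^{-1/2}e^{-C\eps^2n}.
\]
\end{theorem}

A factor $e^{\Theta(\eps^2n)}$ does occur on the complete graph \cite{DLP}. Theorem~\ref{t:main} is sharp for every fixed degree:

\begin{theorem}\label{t:lower}
For each $d\ge3$ there is $c_d>0$ such that the following holds. For all $n\ge2$ and $\delta\in[0,1]$ there is a graph with $n$ vertices and maximum degree at most $d$ on which the zero-field ferromagnet with $(d-1)\tanh\beta=1-\delta$ satisfies
\[
\tmix\ge c_d\,n\,\frac{\log(2+\delta^2n)}{\delta+n^{-1/2}},
\qquad
\Gap\le\frac{\delta+n^{-1/2}}{c_d}.
\]
\end{theorem}

Theorem~\ref{t:lower} is a short deduction from the critical case, which is due to \cite{PS2}. The assumption $d\ge3$ is needed in Theorem~\ref{t:main}, since a long cycle has spectral gap $1-\tanh2\beta\asymp(1-\tanh\beta)^2$.

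\subsection{Standard background}\label{s:back}

The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless we say otherwise. For $x\in\R^V$, we write $|x|$ for the Euclidean norm and $|x|_\infty$ for the maximum norm. For a matrix $X$, we write $\|X\|$ for the operator norm and $\bar X$ for the matrix of absolute values of its entries. Inequalities between vectors or matrices are entrywise. The norm of a symmetric matrix is at most its largest absolute row sum.

\subsubsection{The Ising model}

Let $G=(V,E)$ be a graph, and let $J$ be a symmetric matrix with $J_{uv}=0$ unless $uv\in E$. The Ising model with interactions $J$ and field $h\in\R^V$ is
\[
\mu_{J,h}(\sigma)\propto\exp\bigl(\tfrac12\,\sigma\cdot J\sigma+h\cdot\sigma\bigr),\qquad\sigma\in\{\pm1\}^V .
\]
We write $\mu(f)$ for expectation and $\Cov_\mu(f,\sigma)$ for the vector $(\Cov_\mu(f,\sigma_v))_{v\in V}$.

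In all our applications $|J_{uv}|\le\beta$, $d\ge3$ and $(d-1)\tanh\beta\le1.1$. Then $\tanh\beta\le0.55$ and $d\beta\le2$. Since $\tanh$ is concave on $[0,\infty)$ and $\beta(1-\tanh^2\beta)\ge\frac12\tanh\beta$, we have
\begin{equation}\label{e:slack}
\tanh((1-s)\beta)\le(1-s/2)\tanh\beta,\qquad 0\le s\le1 .
\end{equation}

\subsubsection{Gibbs sampling}

Let $P_v$, $\Var_v$ and $\Ent_v$ denote expectation, variance and entropy under $\mu$ given the spins off $v$. The Gibbs sampler has transition matrix $P=\frac1n\sum_vP_v$. Its mixing time $\tmix$ is the least number of steps after which, from every initial state, the law of the chain is within $1/(2e)$ of $\mu$ in total variation.

Let $\sigma^v$ be $\sigma$ with the spin at $v$ flipped. An update at $v$ flips that spin with probability
\[
c_v(\sigma)=\bigl(1+e^{2\sigma_v(h+J\sigma)_v}\bigr)^{-1}.
\]
In continuous time each vertex is updated at rate one. The Dirichlet form and the spectral gap are
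\[
\cE_\mu(\varphi)=\sum_v\mu(\Var_v\varphi)=\frac12\sum_v\mu\bigl[c_v(\sigma)(\varphi(\sigma)-\varphi(\sigma^v))^2\bigr],
\qquad
\Gap=\inf_\varphi\frac{\cE_\mu(\varphi)}{\Var_\mu\varphi}.
\]

\subsubsection{Entropy}

For $f>0$ put $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$ and $\cD_\mu(f)=\sum_v\mu(\Ent_vf)$. We use the following standard facts; see \cite{CMT,BLM}. For a product measure, $\Ent_\mu f\le\cD_\mu(f)$. For any $\mu$,
\begin{equation}\label{e:facts}
\cE_\mu(\sqrt f)\le\cD_\mu(f),\qquad \Ent_\mu(Pf)\le\Ent_\mu f-\frac1n\cD_\mu(f).
\end{equation}
The second inequality follows from convexity and $\Ent_\mu(P_vf)=\Ent_\mu f-\mu(\Ent_vf)$. If $\Ent_\mu\le\Lambda\cD_\mu$, then expansion around $f=1$ gives $\Gap\ge1/\Lambda$. Finally, if $\mu(f)=1$ then $\mu(f\varphi)\le\Ent_\mu f+\log\mu(e^\varphi)$ for every $\varphi$.

\subsection{A general theorem}

The upper bounds come from a criterion that involves only covariances. Let $A_{s,h}$ denote the covariance matrix of the spins under $\mu_{(1-s)J,h}$.

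\begin{theorem}\label{t:general}
Let $J$ be a symmetric matrix with zero diagonal and absolute row sums at most $2$. Suppose that the following two conditions hold for some $\delta,\alpha\in(0,1]$ and $C_0\ge1$.
\begin{itemize}
\item \textup{Domination}: There are symmetric matrices $\Psi_s$, continuous in $s\in[0,1]$ and with row sums at most $C_0/(\delta+s)$, such that $\bar A_{s,h}\le\Psi_s$ for all $h$.
\item \textup{Random field}: For all $s,t\in(0,1]$, $h\in\R^V$ and $v\in V$, if $g$ has independent $N(0,t)$ coordinates then
\begin{equation}\label{e:RF}
\PP\Bigl(\sum_u|A_{s,h+g}(v,u)|>\frac{1+C_0t^\alpha}{t}\Bigr)\le\frac{C_0}{s}\exp(-t^{-2\alpha}).
\end{equation}
\end{itemize}
Then for every $h$ and every $f>0$, the measure $\mu=\mu_{J,h}$ satisfies
\[
\Ent_\mu f\le\frac{C(C_0,\alpha)}{\delta}\,\cD_\mu(f).
\]
\end{theorem}

The size of $C_0$ affects only the constant in the conclusion. What determines the exponent is the leading coefficient $1$ in \eqref{e:RF}.

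\subsection{Proofs sketch}

\subsubsection{Theorem \ref{t:general} and linear functions}

We use localization twice. The first use bounds $|\Cov_\mu(f,\sigma)|$ by $C\delta^{-1}(\mu(f)\cE_\mu(\sqrt f))^{1/2}$. For this we observe $\sigma$ through Gaussian noise, and express $\sigma-\mu(\sigma)$ through the solution of a linear differential equation whose coefficient is the posterior covariance. Given $\sigma$, the random field condition bounds this coefficient by about $1/t$, apart from rare vertices. The solution therefore grows by a factor of order $\exp\int_\delta^1dt/t=1/\delta$.

The second use turns the interactions off. The entropy lost at time $t$ is controlled by the first bound, and the total is of order $\int_0^1(\delta+t)^{-2}dt\le1/\delta$. Nothing is exponentiated in this step.

The differential equation is the one that governs the derivative of the Brownian transport map \cite{MikShe}; see also \cite{BBD}. Estimating dual Sobolev norms of linear functions first is an idea from convex geometry \cite{BK,KL}.

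\subsubsection{Random fields}

Put $\theta=1/(d-1)$ and consider the critical $d$-regular tree with a field of variance $t$. To first order, the cavity magnetizations $m$ have variance $t/(1-\theta)$. Each step along a path then loses a fraction $(1-\theta^2)m^2\approx(1+\theta)t$ of the influence. The root has $d=(1+\theta)/\theta$ children, so the two factors $1+\theta$ cancel and the susceptibility is about $1/t$.

We prove that no graph and no choice of deterministic fields does asymptotically worse. We work on Weitz's tree of self-avoiding walks \cite{Weitz}, in blocks of $t^{-1/20}$ levels. Anything that spoils the first-order computation, such as a short cycle, a weak edge or a large field, causes a larger loss of its own.

\subsubsection{The critical window}

At the threshold, a change of size $s$ in the field moves each magnetization by $O(s^{1/3})$. This lets us increase the slack by $n^{-1/2}$ at the cost of a constant factor. It also yields a Nash-type inequality, under which the entropy after $k$ steps is $O(n^3/k^2)$. That inequality removes the logarithm at criticality.

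\section{Proofs}

Here we prove Theorem~\ref{t:general}, and deduce Theorems~\ref{t:main} and \ref{t:super} from three lemmas that are proved in Sections~\ref{s:spatial} and \ref{s:random}.

\subsection{Stochastic localization}

We use Eldan's process \cite{Eldan} in its filtering form \cite{EM}; see \cite{EKZ,CE} for its application to Ising models. Let $\mu=\mu_{J,h}$, where $J$ has absolute row sums at most $2$. Let $Q_t$ be a deterministic continuous family of positive semidefinite matrices, and put $\Gamma_t=\int_0^tQ_s\,ds$. Sample $\sigma\sim\mu$ and set
\[
Y_t=\Gamma_t\sigma+\xi_t,
\]
where $\xi$ is an independent continuous centered Gaussian process with independent increments and $\Cov(\xi_t)=\Gamma_t$. The law of $\sigma$ given $(Y_s)_{s\le t}$ is
\[
\mu_t(x)\propto\mu(x)\exp\bigl(Y_t\cdot x-\tfrac12\,x\cdot\Gamma_tx\bigr).
\]
Let $m_t$ and $A_t$ be its mean and covariance matrix. It\^o's formula gives
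\begin{equation}\label{e:ito}
d\mu_t(f)=\Cov_{\mu_t}(f,\sigma)\cdot(dY_t-Q_tm_t\,dt).
\end{equation}
Only the quadratic variation of $Y$ enters this identity, so it also holds conditionally on $\sigma=x$. Without the conditioning, $Y_t-\int_0^tQ_sm_s\,ds$ is a martingale in the filtration of $Y$.

Let $K=J+D$, where $D$ is diagonal with $D_{vv}=\sum_u|J_{uv}|$. Then $K$ is positive semidefinite and $\|K\|\le\|\bar K\|\le4$. Diagonal terms of the quadratic form are constant on $\{\pm1\}^V$. So if $\Gamma_t=bI+aK$, then $\mu_t=\mu_{(1-a)J,\,h+Y_t}$.

We call the choice $\Gamma_t=tK$, $0\le t\le1$, the \emph{edge localization}. For this choice and $f>0$, put $H(t)=\E\Ent_{\mu_t}f$. Applying It\^o's formula to $\mu_t(f)\log\mu_t(f)$ gives
\begin{equation}\label{e:H}
0\le-H'(t)\le2\,\E\,\frac{|\Cov_{\mu_t}(f,\sigma)|^2}{\mu_t(f)} .
\end{equation}
By Jensen's inequality, further conditioning lowers expected entropy, so
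\begin{equation}\label{e:D}
\E\,\cD_{\mu_t}(f)\le\cD_\mu(f).
\end{equation}

\subsection{Proof of Theorem \ref{t:general}}

In this subsection constants may depend on $C_0$ and $\alpha$.

\begin{proposition}\label{p:linear}
Under the hypotheses of Theorem~\ref{t:general}, for every $h$ and every $f>0$,
\[
|\Cov_\mu(f,\sigma)|^2\le C\delta^{-2}\,\mu(f)\,\cE_\mu(\sqrt f).
\]
\end{proposition}

\begin{proof}
Take
\[
\Gamma_t=tI+t^{1+\alpha}K,\qquad \xi_t=B_t+K^{1/2}B'_{t^{1+\alpha}},\qquad0\le t\le1,
\]
where $B$ and $B'$ are independent standard Brownian motions. Then $A_t=A_{t^{1+\alpha},\,h+Y_t}$, the measure $\mu_1$ is a product, and $\|\bar Q_t\|\le1+8t^\alpha$. Write $\E_x$ for expectation given $\sigma=x$.

For a bounded matrix function $F$, let $U^F_{s,t}$ solve $\partial_tU^F_{s,t}=U^F_{s,t}F_t$ with $U^F_{s,s}=I$. The series expansion of the solution shows that $\|U^F_{s,t}\|\le\exp\int_s^t\|F_r\|\,dr$. It also shows that if $\bar F\le F'$, then the entries of $U^F$ are bounded in absolute value by those of $U^{F'}$.

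\emph{Step 1: an identity.} Given $\sigma=x$, equation \eqref{e:ito} says that
\[
d(x-m_t)=-A_tQ_t(x-m_t)\,dt-A_t\,d\xi_t .
\]
Hence $U^{AQ}_{0,t}(x-m_t)$ is a martingale, and $x-m_0=\E_x[U^{AQ}_{0,1}(x-m_1)]$. Multiply by $f(x)\mu(x)$, sum over $x$, and condition on $Y$. This gives
\begin{equation}\label{e:identity}
\Cov_\mu(f,\sigma)=\E\bigl[U^{AQ}_{0,1}\Cov_{\mu_1}(f,\sigma)\bigr].
\end{equation}

\emph{Step 2: the growth of the solution.} Put $U=U^{\bar A\bar Q}$. Fix $x$, and let $\zeta\ge0$ be any random vector with $(\E_x\zeta_w^4)^{1/4}\le b_w$ for all $w$. We claim that
\begin{equation}\label{e:growth}
\E_x|U_{0,1}\zeta|\le C\delta^{-1}|b| .
\end{equation}

Call $v$ \emph{bad} at time $t$ if $t\ge\delta$ and $\sum_u\bar A_t(v,u)>(1+C_0t^\alpha)/t$. Given $\sigma=x$ and $B'$, the field $h+Y_t$ is a deterministic vector plus $B_t$. By \eqref{e:RF}, the probability given $\sigma=x$ that $v$ is bad is at most
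\[
\pi_t=C_0t^{-2}\exp(-t^{-2\alpha}).
\]
Let $Z_t$ be the diagonal matrix that indicates the bad vertices. Write $\bar A_t\bar Q_t=F_t+F'_t$, where
\[
F_t=(I-Z_t)\bar A_t(I-Z_t)\bar Q_t .
\]
For $t\ge\delta$ we have $\|F_t\|\le(1+Ct^\alpha)/t$, by the definition of bad vertices. For $t<\delta$ we have $\|F_t\|\le C/\delta$, by domination. So, surely,
\[
\|U^F_{0,t}\|\le C/\delta\qquad\text{for all }t\le1 .
\]

Write $\widehat\Psi_t=\Psi_{t^{1+\alpha}}$, so that $\|\widehat\Psi_t\|\le C_0t^{-1-\alpha}$. Domination gives
\[
0\le F'_t\le(Z_t\widehat\Psi_t+\widehat\Psi_tZ_t)\bar Q_t,\qquad
0\le U_{t,1}\le U^{\widehat\Psi\bar Q}_{t,1}.
\]
The last matrix is deterministic and has norm at most $\exp(Ct^{-\alpha})$. For any deterministic matrix $X\ge0$, the inequalities of H\"older and Minkowski give
\[
\bigl(\E_x(Z_tX\zeta)_v^2\bigr)^{1/2}\le\pi_t^{1/4}(Xb)_v,
\qquad\text{and so}\qquad
\E_x|Z_tX\zeta|\le\pi_t^{1/4}\|X\|\,|b| .
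\]
Therefore
\[
\E_x|F'_tU_{t,1}\zeta|\le C\pi_t^{1/4}\,t^{-2}\exp(Ct^{-\alpha})\,|b| .
\]
The right side is integrable over $t\in(0,1]$. The claim \eqref{e:growth} now follows from Duhamel's formula
\[
U_{0,1}=U^F_{0,1}+\int_0^1U^F_{0,t}\,F'_t\,U_{t,1}\,dt .
\]

\emph{Step 3: the Dirichlet form.} Let $\tilde c_w(x)=(1+e^{2x_w(h+Y_1)_w})^{-1}$ be the flip probability for $\mu_1$. Since $\mu_1$ is a product measure, conditioning on the spins off $w$ gives
\[
|\Cov_{\mu_1}(f,\sigma_w)|\le2\sum_x\mu_1(x)\,\tilde c_w(x)\,(f(x)-f(x^w))_+ .
\]
We have $Y_1-J\sigma=(I+D)\sigma+\xi_1$, so $\tilde c_w(\sigma)\le e^{6+2|\xi_1(w)|}c_w(\sigma)$. Since $\mu_1$ is the law of $\sigma$ given $Y$, identity \eqref{e:identity} yields
\[
|\Cov_\mu(f,\sigma)|\le\E|U_{0,1}\zeta|,\qquad
\zeta_w=2e^{6+2|\xi_1(w)|}\,c_w(\sigma)\,(f(\sigma)-f(\sigma^w))_+ .
\]
The variable $\xi_1(w)$ is Gaussian, has variance at most $3$, and is independent of $\sigma$. So \eqref{e:growth} applies with
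\[
b_w=C\sqrt{f(x)\,c_w(x)}\;\bigl|\sqrt{f(x)}-\sqrt{f(x^w)}\bigr| .
\]
Averaging over $x\sim\mu$ and using the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
For $t,s\in[0,1]$ we have $(1-s)(1-t)=1-s'$ with $s'\ge\max(s,t)$. Hence $(1-t)J$ satisfies the hypotheses with $(\delta+t)/2$ and $2C_0$ in place of $\delta$ and $C_0$. Run the edge localization and apply Proposition~\ref{p:linear} to $\mu_t$. By \eqref{e:facts}, \eqref{e:H} and \eqref{e:D},
\[
-H'(t)\le C(\delta+t)^{-2}\,\cD_\mu(f).
\]
Since $\mu_1$ is a product measure, $H(1)\le\cD_\mu(f)$. Integrating gives $\Ent_\mu f=H(0)\le C\delta^{-1}\cD_\mu(f)$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:super}}

Infinite graphs are treated in Section~\ref{s:infinite}. For finite graphs we need three lemmas. In each of them the maximum degree is at most $d$, where $d\ge3$, and $|J_{uv}|\le\beta$.

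\begin{lemma}\label{l:dom}
If $(d-1)\tanh\beta=1-\delta<1$, then the domination condition holds with $C_0=5$.
\end{lemma}

\begin{lemma}\label{l:rf}
If $(d-1)\tanh\beta\le1$, then the random field condition holds with $\alpha=1/240$ and an absolute constant $C_0$.
\end{lemma}

\begin{lemma}\label{l:window}
Suppose that $(d-1)\tanh\beta\le1+\eps$ with $0\le\eps\le1/10$. For every field, the covariance matrix of $\mu$ has norm at most $C(\sqrt n+\eps n)$, and for all $f>0$,
\begin{equation}\label{e:stab1}
\frac{|\Cov_\mu(f,\sigma)|^2}{\mu(f)}\le C(\sqrt n+\eps n)\Ent_\mu f .
\end{equation}
If $\eps=0$, then also
\begin{equation}\label{e:stab2}
\frac{|\Cov_\mu(f,\sigma)|^2}{\mu(f)}\le C\sqrt{n\,\mu(f)\Ent_\mu f}.
\end{equation}
\end{lemma}

Lemma~\ref{l:dom} is a standard consequence of \cite{Weitz}. For ferromagnets, the norm bound in Lemma~\ref{l:window} is due to Pei \cite{Pei}. Most of our work goes into Lemma~\ref{l:rf}.

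\medskip\noindent\emph{Entropy inequalities.}
Suppose first that $\delta\ge0$, and put $\gamma=\delta+n^{-1/2}$. Theorem~\ref{t:general} and Lemmas~\ref{l:dom} and \ref{l:rf} give $\Ent_\mu f\le C\delta^{-1}\cD_\mu(f)$ whenever $\delta>0$. Run the edge localization. By \eqref{e:slack}, $\mu_s$ has slack at least $s/2$. So by \eqref{e:D},
\begin{equation}\label{e:Hs}
H(s)\le\frac Cs\,\cD_\mu(f),\qquad0<s\le1 .
\end{equation}
By \eqref{e:H} and \eqref{e:stab1} we have $-H'\le C\sqrt n\,H$, so $H(0)\le CH(n^{-1/2})\le C\sqrt n\,\cD_\mu(f)$. The better of the two bounds on $\Ent_\mu f$ gives \eqref{e:AT}, and hence the bound on the gap.

Using \eqref{e:stab2} instead, with the Cauchy--Schwarz inequality and $\E\mu_t(f)=\mu(f)$, we get $-H'(t)\le C\sqrt{n\mu(f)H(0)}$. Hence $H(0)\le2H(s)+Cs^2n\mu(f)$. With \eqref{e:Hs}, this shows that
\begin{equation}\label{e:nash}
\Ent_\mu f\le C\Lambda\Bigl(\frac1s\,\cD_\mu(f)+s^2n\,\mu(f)\Bigr),\qquad0<s\le1,
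\end{equation}
holds with $\Lambda=1$.

In the setting of Theorem~\ref{t:super}, \eqref{e:H} and \eqref{e:stab1} give $H(0)\le\Lambda H(2\eps)$ with $\Lambda=e^{C(1+\eps^2n)}$. By \eqref{e:slack}, $\mu_{2\eps}$ has nonnegative slack. Apply the inequalities just proved to $\mu_{2\eps}$ and average. We obtain $\Ent_\mu f\le C\Lambda\sqrt n\,\cD_\mu(f)$, which bounds the gap. We also obtain \eqref{e:nash} with this value of $\Lambda$.

\medskip\noindent\emph{Mixing times.}
Start the sampler from any state, and let $k_0=\lceil n\log(100n)\rceil$. With probability at least $0.99$, every vertex is updated in the first $k_0$ steps. Let $\nu$ be the law at time $k_0$ conditioned on this event. Considering the last update of each vertex gives
\[
\nu(x)\le\prod_v\max_{x'}\mu(x_v\mid x'_{V\setminus v}),
\qquad\text{while}\qquad
\mu(x)\ge\prod_v\min_{x'}\mu(x_v\mid x'_{V\setminus v}).
\]
Whatever the fields, corresponding factors differ by a ratio of at most $e^{4d\beta}\le e^8$. Thus the entropies $E_k=\Ent_\mu(P^k(\nu/\mu))$ satisfy $E_k\le E_0\le8n$.

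Apply \eqref{e:nash} with $s=c\sqrt{E_k/(\Lambda n)}\le1$, where $c$ is small enough that the last term is at most $E_k/2$. Together with \eqref{e:facts}, this gives
\[
E_{k+1}\le E_k-c(\Lambda n)^{-3/2}E_k^{3/2}.
\]
So $E_k^{-1/2}$ increases by at least $c(\Lambda n)^{-3/2}$ in each step, and
\begin{equation}\label{e:poly}
E_k\le C(\Lambda n)^3/k^2 .
\end{equation}
By Pinsker's inequality, $\tmix\le k_0+k$ as soon as $E_k\le0.02$. This proves Theorem~\ref{t:super}.

For Theorem~\ref{t:main}, \eqref{e:poly} gives $E_k\le Cn\gamma^2\le C(1+\delta^2n)$ at $k=\lceil n/\gamma\rceil$. By \eqref{e:AT} and \eqref{e:facts} we also have $E_{k+1}\le(1-c\gamma/n)E_k$. Hence
\[
\tmix\le k_0+Cn\gamma^{-1}\log(2+\delta^2n).
\]
The second term is at least $cn\log n$, as one sees by treating $\delta\ge n^{-1/4}$ and $\delta<n^{-1/4}$ separately. So it absorbs $k_0$. \qed

\section{Spatial mixing}\label{s:spatial}

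\subsection{SAW trees}

Fix $v\in V$. The tree of self-avoiding walks has as its nodes the self-avoiding paths $z$ in $G$ that start at $v$. The children of a path are its extensions by one edge, and we write $y\le z$ when $y$ is a prefix of $z$. The \emph{label} $[z]$ is the last vertex of $z$. The root has at most $d$ children and every other node has at most $d-1$. No two nodes with the same label are comparable.

For a node $z$ other than the root, let $\vartheta_z$ be the hyperbolic tangent of the interaction on its last edge, and put $\phi_z(x)=\artanh(\vartheta_z\tanh x)$. We use Weitz's theorem in the following form.

\begin{lemma}[Weitz \cite{Weitz}]\label{l:weitz}
There are numbers $b_z$, not depending on $h$, such that the solution of
\begin{equation}\label{e:rec}
x_z=h_{[z]}+b_z+\sum_{y\text{ child of }z}\phi_y(x_y)
\end{equation}
satisfies $\mu_{J,h}(\sigma_v)=\tanh x_{\mathrm{root}}$.
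\end{lemma}

\begin{proof}
Let $u_1,\dots,u_k$ be the neighbors of $v$. Conditioning on $\sigma_v=\pm1$ deletes $v$ and adds $\pm J_{vu_i}$ to the field at each $u_i$. Changing these signs one at a time gives
\[
\artanh\mu(\sigma_v)=h_v+\sum_i\artanh\bigl(\tanh(J_{vu_i})\,\mu^{(i)}(\sigma_{u_i})\bigr).
\]
Here $\mu^{(i)}$ is the model on $G-v$ in which $J_{vu_j}$ is added to the field at $u_j$ for $j<i$ and subtracted for $j>i$. The lemma follows by induction on the number of vertices.
\end{proof}

Let $A$ be the covariance matrix, so that $A(v,u)=\partial\mu(\sigma_v)/\partial h_u$. Differentiating \eqref{e:rec} gives
\begin{equation}\label{e:paths}
|A(v,u)|\le\sum_{z:\,[z]=u}\ \prod_{\mathrm{root}<y\le z}|\phi_y'(x_y)| ,
\end{equation}
where
\begin{equation}\label{e:phi}
|\phi_y'(x)|=|\vartheta_y|\,\frac{1-\tanh^2x}{1-\vartheta_y^2\tanh^2x}\le|\vartheta_y|\bigl(1-(1-\vartheta_y^2)\tanh^2x\bigr).
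\end{equation}

\subsection{Proof of Lemma \ref{l:dom}}

Put $\vartheta=\tanh((1-s)\beta)$. Let $\Psi_s(v,u)$ be the sum of $\vartheta^{\,\mathrm{length}}$ over the self-avoiding paths from $v$ to $u$. This matrix is symmetric, and it dominates $\bar A_{s,h}$ by \eqref{e:paths}. By \eqref{e:slack},
\[
(d-1)\vartheta\le(1-\delta)(1-s/2)\le1-(\delta+s)/3 .
\]
So the row sums of $\Psi_s$ are at most $\frac32\sum_{k\ge0}((d-1)\vartheta)^k\le5/(\delta+s)$. \qed

\subsection{Proof of Lemma \ref{l:window}}

The idea of combining a cube-root bound on the magnetization with exponential moments is taken from \cite{Pei}, which builds on \cite{CDKP}. We use the tree in place of correlation inequalities, so that interactions of either sign are allowed. We first show that
\begin{equation}\label{e:response}
|\mu_{J,h+a}(\sigma_v)-\mu_{J,h}(\sigma_v)|\le C(s^{1/3}+\sqrt\eps)\qquad\text{whenever }|a|_\infty\le s .
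\end{equation}
We may assume $s\le1$. Let $2r$ be the largest difference between the two solutions of \eqref{e:rec} at a node other than the root. Since $|\phi_y|\le\beta$, we have $r\le3$. By \eqref{e:phi},
\[
(d-1)|\phi_y'(x)|\le(1+\eps)\bigl(1-\tfrac12\tanh^2x\bigr),
\]
and the right side is even and decreasing in $|x|$. Applying \eqref{e:rec} at a node where the largest difference is attained, we get
\[
2r\le s+(1+\eps)\int_{-r}^r\bigl(1-\tfrac12\tanh^2x\bigr)\,dx\le s+(1+\eps)(2r-cr^3).
\]
Hence $r\le C(s^{1/3}+\sqrt\eps)$. The difference at the root is at most $s+Cr$, which proves \eqref{e:response}.

Let $a$ have $|a|_\infty\le1$ and at most $k$ nonzero coordinates, and put $X_a=a\cdot(\sigma-\mu(\sigma))$. The derivative of $\log\mu(e^{sX_a})$ in $s$ is $a\cdot(\mu_{J,h+sa}(\sigma)-\mu_{J,h}(\sigma))$. So \eqref{e:response} gives
\begin{equation}\label{e:laplace}
\log\mu(e^{\pm sX_a})\le Cks\,(s^{1/3}+\sqrt\eps),\qquad s\ge0 .
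\end{equation}
Taking $s=(k^{3/4}+k\sqrt\eps)^{-1}$ shows that $X_a$ has standard deviation at most $C(k^{3/4}+k\sqrt\eps)$.

Now let $a$ be any unit vector. Its $i$th largest coordinate is at most $i^{-1/2}$ in absolute value. Splitting the sorted coordinates into dyadic blocks, we bound the standard deviation of $X_a$ by
\[
C\sum_{j\ge0:\,2^j\le n}2^{-j/2}\bigl(2^{3j/4}+2^j\sqrt\eps\bigr)\le C\bigl(n^{1/4}+\sqrt{\eps n}\bigr).
\]
Thus $\|A\|\le\Sigma:=C(\sqrt n+\eps n)$.

For the remaining claims we may assume $\mu(f)=1$. Put $\Delta=\Cov_\mu(f,\sigma)$, so that $a\cdot\Delta=\mu(fX_a)$. The norm bound holds for every field, so $\log\mu(e^{X_a})\le\Sigma|a|^2/2$ for all $a$. Hence $a\cdot\Delta\le\Ent_\mu f+\Sigma|a|^2/2$, and the choice $a=\Delta/\Sigma$ gives \eqref{e:stab1}. (This is the entropic stability argument of \cite{CE}.)

Finally, let $\eps=0$. Let $\Delta_k^*$ be the $k$th largest of the numbers $|\Delta_v|$. Let $a$ equal $\sgn\Delta_v$ on the $k$ largest coordinates and $0$ elsewhere. By \eqref{e:laplace},
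\[
sk\Delta_k^*\le\Ent_\mu f+Cks^{4/3}\qquad\text{for all }s>0 .
\]
Optimizing over $s$ gives $\Delta_k^*\le C(k^{-1}\Ent_\mu f)^{1/4}$. Summing the squares over $k\le n$ proves \eqref{e:stab2}. \qed

\section{Random fields}\label{s:random}

This section is devoted to Lemma~\ref{l:rf}. Put $\theta=1/(d-1)\le1/2$. We consider a model with $|\vartheta_z|\le\theta$ for all $z$ and with field $h+g$, where $g$ has independent $N(0,t)$ coordinates. We assume that $t$ is smaller than a suitable absolute constant $t_0$, and we set
\[
\ell=\lfloor t^{-1/20}\rfloor,\qquad\eta=\ell^{-1/12}.
\]
In particular $t\le\ell^{-20}$.

\subsection{Losses along the tree}

Write $h_z=h_{[z]}+b_z$, which is deterministic. The recursion \eqref{e:rec} becomes
\begin{equation}\label{e:rec2}
x_z=h_z+g_{[z]}+\sum_{y\text{ child of }z}\phi_y(x_y).
\end{equation}
For a node $z$ other than the root, put $m_z=\tanh x_z$, and define the \emph{loss}
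\[
L_z=1-|\phi_z'(x_z)|/\theta\in[0,1].
\]
By \eqref{e:phi},
\begin{equation}\label{e:loss}
L_z\ge(1-\theta^2)m_z^2,\qquad L_z\ge1-|\vartheta_z|/\theta .
\end{equation}

Fix a node $o$ other than the root. For $z\ge o$, let $|z|$ be the depth of $z$ below $o$, and put
\[
\pi(z)=\theta^{|z|},\qquad W(z)=\prod_{o<y\le z}(1-L_y),\qquad
p_k=\sum_{|z|=k}\pi(z),\qquad S_k=\sum_{|z|=k}\pi(z)W(z).
\]
Consider the walk from $o$ that moves to each child with probability $\theta$ and stops with the remaining probability. It visits $z$ with probability $\pi(z)$ and reaches depth $k$ with probability $p_k$. In particular $\pi$ gives mass at most one to any set of pairwise incomparable nodes, and $S_k\le p_k\le1$.

\begin{lemma}\label{l:block}
There is an absolute constant $C_1$ such that the following holds with $\kappa=(1-C_1\eta)(1+\theta)t$. For each node $o$ other than the root there is a deterministic $k\in\{\ell,2\ell\}$ such that
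\[
\PP(S_k>1-\kappa k)\le4e^{-\sqrt\ell/2}.
\]
\end{lemma}

We decrease $t_0$ if necessary so that $C_1\eta\le1/2$.

\begin{proof}[Proof of Lemma~\ref{l:rf}]
For $t\ge t_0$, the right side of \eqref{e:RF} exceeds one if $C_0$ is large. So let $t<t_0$, and apply the above to the interactions $(1-s)J$. By \eqref{e:slack} and \eqref{e:loss}, every loss is at least $s/2$.

Let $\chi_o=\sum_{j\ge0}S_j$, computed from the node $o$. With $k$ as in Lemma~\ref{l:block}, we have $\chi_o\le k+\sum_{|z|=k}\pi(z)W(z)\chi_z$. Therefore
\[
\chi_o-\frac1\kappa\le k-\frac{1-S_k}{\kappa}+\sum_{|z|=k}\pi(z)W(z)\Bigl(\chi_z-\frac1\kappa\Bigr),
\]
and so
\[
\Bigl(\chi_o-\frac1\kappa\Bigr)_+\le2\ell\,\one\{S_k>1-\kappa k\}+\Bigl(1-\frac s2\Bigr)\sum_{|z|=k}\pi(z)\Bigl(\chi_z-\frac1\kappa\Bigr)_+ .
\]
Take expectations, and then the maximum over the finitely many nodes $o$. This gives
\[
\max_o\E(\chi_o-1/\kappa)_+\le16\,\ell\,e^{-\sqrt\ell/2}/s .
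\]
By \eqref{e:paths} and $d\theta=1+\theta$,
\[
\sum_u|A_{s,h+g}(v,u)|\le1+\frac{1+\theta}{\kappa}+\theta\sum_{o\text{ child of the root}}(\chi_o-1/\kappa)_+ .
\]
By Markov's inequality, the last term exceeds $1$ with probability at most
\[
24\,\ell\,e^{-\sqrt\ell/2}/s\le Cs^{-1}\exp(-t^{-1/120}).
\]
Since $2+(1+\theta)/\kappa\le(1+Ct^{1/240})/t$, the lemma follows.
\end{proof}

It remains to prove Lemma~\ref{l:block}. Note that $\kappa\le2t$. If $p_{2\ell}\le1-4t\ell$, then $S_{2\ell}\le1-2\kappa\ell$ surely, and we take $k=2\ell$. From now on we take $k=\ell$ and assume that
\begin{equation}\label{e:full}
1-p_{2\ell}\le4t\ell .
\end{equation}

\subsection{The linearized recursion}

We work with functions on the nodes $z\ge o$ with $1\le|z|\le\ell$. The norms $\|\cdot\|_p$ and the inner product $\langle\cdot,\cdot\rangle$ refer to the measure $\pi$ on this set, whose total mass is at most $\ell$. Define
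\[
(T\varphi)(z)=\theta\sum_{y\text{ child of }z}\sgn(\vartheta_y)\,\varphi(y)\quad\text{for }|z|<\ell,
\qquad(T\varphi)(z)=0\quad\text{for }|z|=\ell,
\]
with $\sgn0=1$. Let $\bar T$ be the same operator without the signs. By Jensen's inequality, $T$ and $\bar T$ are contractions on every $L^p(\pi)$.

Put $q=1-\eta$ and $R=(I-qT)^{-1}$. Then $R$ has norm at most $1/\eta$ on every $L^p(\pi)$. Moreover,
\begin{equation}\label{e:resolvent}
\|R(I-T)\varphi\|_2\le q^{-1}\|\varphi\|_2 .
\end{equation}
Indeed, with $\psi=R\varphi$ we have $\varphi=\eta\psi+q(I-T)\psi$ and $\langle\psi,(I-T)\psi\rangle\ge0$. So $\|\varphi\|_2\ge q\|(I-T)\psi\|_2$, and $R$ commutes with $T$.

For $g\in\R^V$, let $\tilde g(z)=g_{[z]}\one\{|z|<\ell\}$ and $\Pi g=R\tilde g$. The nodes with a given label have total mass at most one. Hence
\begin{equation}\label{e:lip}
\|\tilde g\|_2\le|g|,\qquad\|\tilde g\|_4\le|g|,\qquad\|\Pi g\|_2\le|g|/\eta .
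\end{equation}
The next lemma shows that the Hilbert--Schmidt norm of $\Pi:\R^V\to L^2(\pi)$ is essentially at least as large as it would be if $G$ were a regular tree.

\begin{lemma}\label{l:HS}
Under \eqref{e:full}, we have $\|\Pi\|_{\HS}^2\ge(1-C\eta)\,\ell/(1-\theta)$.
\end{lemma}

\begin{proof}
Expanding $R$ as a power series gives
\[
\|\Pi\|_{\HS}^2=\sum_z\pi(z)\sum_{w\in V}\Bigl(\sum_{u\ge z,\ |u|<\ell,\ [u]=w}\pm(q\theta)^{|u|-|z|}\Bigr)^2 .
\]
When the square is expanded, the diagonal terms contribute
\[
\sum_{j=1}^{\ell-1}p_j\sum_{i=0}^{j-1}(q^2\theta)^i\ge p_{2\ell}\,\frac{\ell-2}{1-q^2\theta}\ge(1-C\eta)\frac{\ell}{1-\theta}.
\]
It suffices to show that the other terms have total absolute value at most one. The idea is that two paths with the same endpoint form a cycle, and a walk around this cycle runs into a missing child.

Call $(u,u')$ a \emph{collision} if $u\ne u'$, $[u]=[u']$ and $|u|,|u'|<\ell$. Let $a$ be the last common ancestor of $u$ and $u'$, which differs from both. Give the collision the weight $\theta^{|u|+|u'|-|a|}$. Summing over $z\le a$ shows that the off-diagonal terms total at most twice the weight of all collisions.

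Call a collision \emph{simple} if no node $y$ with $a<y<u$ has the label of a node $y'$ with $a<y'\le u'$. Every collision $(u,u')$ extends a simple collision $(u_1,u_1')$ with the same $a$: take $u_1$ to be the first node after $a$ on $u$ whose label occurs after $a$ on $u'$. For fixed $(u_1,u_1')$, the sum of $\theta^{|u|-|u_1|}$ over the possible $u$ is at most $\ell$. For fixed $u$, the possible $u'$ are pairwise incomparable, so the sum of $\theta^{|u'|-|u_1'|}$ over them is at most one. Thus the weight of all collisions is at most $\ell$ times the weight of the simple ones.

Given a simple collision, continue the path $u$ through the labels of the nodes strictly between $a$ and $u'$, in reverse order. The resulting path $\omega$ is self-avoiding, and
\[
|\omega|=|u|+|u'|-|a|-1<2\ell .
\]
Its endpoint is adjacent to $[a]$. The nodes $u$ and $u'$ cannot both be children of $a$, so $|\omega|\ge|a|+2$. Hence $[a]$ is a neighbor of $[\omega]$ that labels neither a child nor the parent of $\omega$. So for a given $\omega$ there are at most $N(\omega)$ choices of $a$, where $N(\omega)$ is $d-1$ minus the number of children of $\omega$.

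The triple $(\omega,a,|u|)$ determines the collision. The simple collisions therefore have weight at most
\[
\ell\sum_{|\omega|<2\ell}\theta^{|\omega|+1}N(\omega)=\ell\sum_{j<2\ell}(p_j-p_{j+1})=\ell(1-p_{2\ell})\le4t\ell^2 .
\]
So the off-diagonal terms total at most $8t\ell^3\le1$.
\end{proof}

\subsection{Proof of Lemma \ref{l:block}}

\emph{Step 1: a likely event.} Define the deterministic function
\[
\hat h(z)=h_z\,\one\{|z|<\ell,\ |h_z|\le\ell^{-2}\}.
\]
We claim that with probability at least $1-4e^{-\sqrt\ell/2}$,
\begin{align}
\|\Pi g\|_2^2&\ge(1-C\eta)\,\frac{t\ell}{1-\theta},\label{e:g1}\\
\|\tilde g\|_4&\le3\sqrt t\,\ell^{1/4},\label{e:g2}\\
|\langle\Pi g,R\hat h\rangle|&\le\sqrt t\,\ell^{1/4}\eta^{-2}\|\hat h\|_2 .\label{e:g3}
\end{align}
Recall from \cite{BLM} that a $1$-Lipschitz function of $g$ has variance at most $t$. It exceeds its mean by $\sqrt t\,\ell^{1/4}$ with probability at most $e^{-\sqrt\ell/2}$, and the same holds for deviations below the mean.

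We apply this using \eqref{e:lip}. First, $\E\|\Pi g\|_2^2=t\|\Pi\|_{\HS}^2$, so $\E\|\Pi g\|_2\ge\sqrt t\,(\|\Pi\|_{\HS}-1/\eta)$. Since $(1+\ell^{1/4})/\eta\le2\eta\sqrt\ell$, Lemma~\ref{l:HS} gives \eqref{e:g1}. Next, $\E\|\tilde g\|_4^4\le3t^2\ell$, which gives \eqref{e:g2}. Finally, $\langle\Pi g,R\hat h\rangle$ is a linear function of $g$ with Lipschitz constant at most $\eta^{-2}\|\hat h\|_2$, which gives \eqref{e:g3}.

The rest of the proof is deterministic. We assume \eqref{e:g1}--\eqref{e:g3} and show that $1-S_\ell\ge\kappa\ell$. We may also assume that $1-S_\ell\le2t\ell$, since otherwise we are done. By \eqref{e:g2} and H\"older's inequality, $\|\tilde g\|_2\le3\sqrt{t\ell}$.

\emph{Step 2: truncating the losses.} Call $z$ \emph{heavy} if $L_z>\ell^{-2}$, and \emph{light} otherwise. Define
\[
\rho(z)=\min(\ell^2L_z,1),\qquad\varphi(z)=m_z\,\one\{z\text{ is light}\}.
\]
Let $X$ be the sum of $\ell^{-2}\rho$ over the nodes of depth $1,\dots,\ell$ visited by the walk from $o$. Then $X\le1/\ell$ and $S_\ell\le\E_{\mathrm{walk}}\,e^{-X}$. Using $1-e^{-X}\ge(1-1/\ell)X$ and \eqref{e:loss}, we get
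\begin{equation}\label{e:capped}
1-S_\ell\ge(1-1/\ell)\,\ell^{-2}\|\rho\|_1\ge(1-1/\ell)(1-\theta^2)\|\varphi\|_2^2 .
\end{equation}
In particular $\|\rho\|_1\le Ct\ell^3$ and $\|\varphi\|_2\le C\sqrt{t\ell}$.

\emph{Step 3: linearization.} For every node $y$ with $1\le|y|\le\ell$,
\[
|\phi_y(x_y)-\theta\sgn(\vartheta_y)\varphi(y)|\le C\theta\rho(y).
\]
For heavy $y$ this holds because $|\phi_y|\le2\theta$ and $\rho(y)=1$. For light $y$ the left side is at most $|\vartheta_ym_y|^3+\theta-|\vartheta_y|$, which is at most $C\theta L_y$ by \eqref{e:loss}. Similarly, $|x_z-\varphi(z)|\le Cm_z^2\le C\rho(z)$ for light $z$.

Put $\psi=(I-T)\varphi$. By \eqref{e:rec2}, every light $z$ with $|z|<\ell$ satisfies
\begin{equation}\label{e:lin}
|\psi(z)-h_z-\tilde g(z)|\le r(z),\qquad\text{where } r=C(\rho+\bar T\rho).
\end{equation}
We take $C\ge1$ here, so that $r\ge1$ at heavy nodes. We have
\[
r\le C,\qquad\|r\|_1\le Ct\ell^3,\qquad|\psi|\le2,\qquad\|\psi\|_2\le C\sqrt{t\ell}.
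\]

\emph{Step 4: the error terms.} Define $e$ by
\begin{equation}\label{e:decomp}
(I-T)\varphi=\tilde g+\hat h+e .
\end{equation}
We claim that
\begin{equation}\label{e:errors}
\|\hat h\|_2\le C\sqrt{t\ell},\qquad\|e\|_{4/3}\le C\sqrt{t\ell}.
\end{equation}

At every node, $|\hat h|\le|\psi|+|\tilde g|+\min(r,\ell^{-2})$. This follows from \eqref{e:lin} at light nodes, and from $r\ge1$ at heavy ones. Since $\|\min(r,\ell^{-2})\|_2^2\le\ell^{-2}\|r\|_1\le Ct\ell$, the first bound in \eqref{e:errors} follows.

Let $\mathcal B$ be the set of nodes with $|z|<\ell$ that are heavy or have $|h_z|>\ell^{-2}$. On $\mathcal B$ we have $|\psi|+|\tilde g|+r\ge\ell^{-2}$. By Markov's inequality,
\[
\pi(\mathcal B)\le C\ell^4\bigl(\|\psi\|_2^2+\|\tilde g\|_2^2\bigr)+C\ell^2\|r\|_1\le Ct\ell^5 .
\]
We now bound $e$ on three sets.
\begin{itemize}
\item On level $\ell$ we have $e=\varphi$. This level has mass at most one, so it contributes at most $\|\varphi\|_2$ to $\|e\|_{4/3}$.
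\item On $\mathcal B$ we have $|e|\le3+|\tilde g|$. This contributes at most $3\pi(\mathcal B)^{3/4}+\|\tilde g\|_4\,\pi(\mathcal B)^{1/2}$.
\item At all other nodes $|e|\le r$, by \eqref{e:lin}. This contributes at most $C\|r\|_1^{3/4}$.
\end{itemize}
Since $t\le\ell^{-20}$, each contribution is at most $C\sqrt{t\ell}$. This proves \eqref{e:errors}.

\emph{Step 5: testing against the noise.} Apply $R$ to \eqref{e:decomp} and take the inner product with $\Pi g=R\tilde g$. By \eqref{e:resolvent},
\[
q^{-1}\|\varphi\|_2\,\|\Pi g\|_2\ge\|\Pi g\|_2^2-|\langle\Pi g,R\hat h\rangle|-\|R\tilde g\|_4\,\|Re\|_{4/3}.
\]
By \eqref{e:g2}, \eqref{e:g3} and \eqref{e:errors}, each of the last two terms is at most $C\eta^{-2}t\ell^{3/4}=C\eta\,t\ell$. With \eqref{e:g1}, this gives
\[
\|\varphi\|_2^2\ge(1-C\eta)\,\frac{t\ell}{1-\theta}.
\]
Substituting into \eqref{e:capped}, we obtain $1-S_\ell\ge(1-C_1\eta)(1+\theta)\,t\ell=\kappa\ell$ for a large enough absolute constant $C_1$. \qed

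\section{Lower bounds}

We prove Theorem~\ref{t:lower}. In this section the field is zero and constants may depend on $d$. Let $M=\sum_v\sigma_v$ and $\beta_c=\artanh(1/(d-1))$.

Prodromidis and Sly \cite{PS2} proved that at $\beta_c$, on the random $d$-regular graph with $N$ vertices, $N^{-3/4}M$ has a nondegenerate limit law. We use only the following consequence. There are $N_0\ge2$ and $c_1>0$ such that for every even $N\ge N_0$, some $d$-regular graph $G_N$ on $N$ vertices has $\Var_{\beta_c}M\ge c_1N^{3/2}$.

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Let $A$ be the covariance matrix on $G_N$ at an inverse temperature $\beta\le\beta_c$. The Lebowitz inequality \cite{Leb} states that
\[
\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\le A(x,u)A(y,v)+A(x,v)A(y,u).
\]
Together with Lemma~\ref{l:window}, it gives
\[
\frac{d}{d\beta}\Var_\beta M\le2\sum_{uv\in E}(A\one)_u(A\one)_v\le d\,|A\one|^2\le CN^2 .
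\]
Also $\beta_c-\beta\le C\delta$. So there is $c_2\in(0,1]$ such that $\Var_\beta M\ge c_1N^{3/2}/2$ whenever $\delta\sqrt N\le c_2$. Since $\cE_\mu(M)\le N$, the gap on $G_N$ is then at most $CN^{-1/2}$.

Put $\gamma=\delta+n^{-1/2}$, and let $N$ be the largest even integer not exceeding $(c_2/\gamma)^2$. Note that $N\le n$. If $N\ge N_0$, take $k=\lfloor n/N\rfloor$ disjoint copies of $G_N$, together with isolated vertices. If $N<N_0$, then $\gamma\ge c$, and we take $k=n$ isolated vertices. In both cases the graph has $k\ge\max(1,\delta^2n/2)$ identical components, each with gap $\lambda\le\min(1,C\gamma)$. This proves the bound on the gap.

The standard spectral bound \cite[Chapter 12]{LPW} gives $\tmix\ge n/\lambda-1\ge n/(2\lambda)$, which suffices if $k<32$. For $k\ge32$ we use the usual argument for product chains. Let $\varphi$ be an eigenfunction for $\lambda$ on one component, normalized so that $\max\varphi=\max|\varphi|=1$. Let $\Phi$ be the sum of its $k$ copies, and start every component at a maximizer of $\varphi$.

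In continuous time the components are independent. At time $u$, the function $\Phi$ has mean $ke^{-\lambda u}$ and variance at most $k$. Under $\mu$ it has mean zero and variance at most $k$. By Chebyshev's inequality, the total variation distance from $\mu$ at time $u=(2\lambda)^{-1}\log(k/16)$ is at least $1/2$.

The number of updates by time $u$ is Poisson with mean $nu\ge11$. It is therefore less than $nu/4$ with probability at most $1/5$. Since $1/(2e)+1/5<1/2$, we must have $\tmix\ge nu/4$. In all cases $\tmix\ge cn\gamma^{-1}\log(2+\delta^2n)$.
\end{proof}

\section{Infinite graphs}\label{s:infinite}

Let $G$ be countably infinite with maximum degree at most $d$, and let $\delta>0$. By \eqref{e:paths}, the influence on a spin of the boundary condition at distance $R$ is at most $C(1-\delta)^R/\delta$, uniformly in the fields. So, as in \cite{Weitz}, there is a unique Gibbs measure $\mu$, and its tail $\sigma$-field is trivial.

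Let $\varphi$ depend on finitely many spins, and let $W\subset V$ be finite. Given the spins outside $W$, the measure $\mu$ is a finite Ising model with modified fields. The finite case of Theorem~\ref{t:main} gives
\[
\mu\bigl(\Var_\mu(\varphi\mid\sigma_{V\setminus W})\bigr)\le\frac C\delta\sum_{v\in W}\mu(\Var_v\varphi)\le\frac C\delta\,\cE_\mu(\varphi).
\]
As $W\uparrow V$, the left side tends to $\Var_\mu\varphi$, by backward martingale convergence. Such functions $\varphi$ form a core for the dynamics \cite{Liggett}, so $\Gap\ge\delta/C$. This completes the proof of Theorem~\ref{t:main}.

\section{Conclusion}

Theorems~\ref{t:main} and \ref{t:lower} determine the order of the worst-case mixing time and spectral gap for every $d\ge3$ and every $(d-1)\tanh\beta\le1$.

The entropy bound also controls the log-Sobolev constant. The inequality for a two-point space gives $\Ent_v(\varphi^2)\le C(1+|h_v|)\Var_v\varphi$. So \eqref{e:AT} implies
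\[
\Ent_\mu(\varphi^2)\le\frac{C(1+|h|_\infty)}{\delta+n^{-1/2}}\,\cE_\mu(\varphi).
\]
Mossel and Sly asked for a bound that is uniform over graphs, and for fixed $\delta>0$ and bounded fields one follows from \cite{CLV}. By Theorem~\ref{t:lower}, the dependence on $n$ and $\delta$ above is optimal.

\subsection{Open problems}

Our proof uses the maximum degree in an essential way, through the cancellation of the two factors $1+\theta$. It does not cover the Erd\H os--R\'enyi graph $G(n,d/n)$ at its own threshold $d\tanh\beta=1$, where polynomial mixing is known \cite{PS3}. It is natural to expect the mixing time there to be $n^{3/2+o(1)}$.

Theorem~\ref{t:general} could apply to other Ising models. For the ferromagnet on $\mathbb Z^k$ with $k$ large, a version of the random field condition near the lattice critical point would give a spectral gap linear in the distance to that point. We do not know how to verify it. We have also not addressed the optimal critical exponent for the hardcore model, or cutoff for the Ising model when $\delta^2n\to\infty$.

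\begin{thebibliography}{99}
\small

\bibitem{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. \emph{STOC} (2022).

\bibitem{ALO} N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. \emph{FOCS} (2020).

\bibitem{BK} F. Barthe and B. Klartag. Spectral gaps, symmetries and log-concave perturbations. \emph{Bull. Hellenic Math. Soc.} 64 (2020).

\bibitem{BBD} R. Bauerschmidt, T. Bodineau and B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21 (2024).

\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{BGJ} F. Bencs, L. A. Goldberg, M. Jenssen, M. Jerrum, G. Pete, G. Regts and Y. Yin. On the self-intersection time of non-backtracking random walks. arXiv:2608.09729 (2026).

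\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford Univ. Press (2013).

\bibitem{CMT} P. Caputo, G. Menz and P. Tetali. Approximate tensorization of entropy at high temperature. \emph{Ann. Fac. Sci. Toulouse Math.} 24 (2015).

\bibitem{CDKP} C. Carlson, E. Davies, A. Kolla and W. Perkins. Computational thresholds for the fixed-magnetization Ising model. \emph{STOC} (2022).

\bibitem{CCYZ} X. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing at the uniqueness threshold. \emph{STOC} (2025). Corrected version: arXiv:2411.03413.

\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS} (2022).

\bibitem{CLV} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. \emph{STOC} (2021).

\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres. The mixing time evolution of Glauber dynamics for the mean-field Ising model. \emph{Comm. Math. Phys.} 289 (2009).

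\bibitem{EM} A. El Alaoui and A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{EKZ} R. Eldan, F. Koehler and O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{KL} B. Klartag and J. Lehec. Bourgain's slicing problem and KLS isoperimetry up to polylog. \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{Leb} J. L. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.} 35 (1974).

\bibitem{LLP} D. A. Levin, M. J. Luczak and Y. Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. \emph{Probab. Theory Related Fields} 146 (2010).

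\bibitem{LPW} D. A. Levin, Y. Peres and E. L. Wilmer. \emph{Markov Chains and Mixing Times}. Amer. Math. Soc. (2009).

\bibitem{Liggett} T. M. Liggett. \emph{Interacting Particle Systems}. Springer (1985).

\bibitem{Miao} T. Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786 (2026).

\bibitem{MikShe} D. Mikulincer and Y. Shenfeld. The Brownian transport map. \emph{Probab. Theory Related Fields} 190 (2024).

\bibitem{MS} E. Mossel and A. Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.} 41 (2013), 294--328.

\bibitem{Pei} Y. R. Pei. Critical and near-critical influence bounds for ferromagnetic Ising models. arXiv:2609.20866 (2026).

\bibitem{PS1} K.-I. Prodromidis and A. Sly. Polynomial mixing of the critical Glauber dynamics for the Ising model. arXiv:2411.10318 (2024).

\bibitem{PS3} K.-I. Prodromidis and A. Sly. Polynomial mixing of the critical Ising model on sparse Erd\H os--R\'enyi graphs. arXiv:2510.07254 (2025).

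\bibitem{PS2} K.-I. Prodromidis and A. Sly. Distribution of the magnetization of the critical Ising model on sparse random graphs. arXiv:2603.28702 (2026).

\bibitem{Weitz} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC} (2006), 140--149.

\end{thebibliography}
\end{document}
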